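\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cY}{\mathscr{Y}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\tX}{\widetilde{\mathscr{X}}}
\newcommand{\tY}{\widetilde{\mathscr{Y}}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Spec}{Spec}
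\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\rd}{rd}

\begin{document}
\title[Stable reduction of covers]{A ramification bound for the stable reduction of covers of curves, with applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a complete discretely valued field with algebraically closed residue field of characteristic $p>0$, and let $X$ be a marked curve with stable reduction over $K$. We show that every cover of $X$ which is tamely branched at the marked points has a model with stable reduction over an extension of $K$ whose ramification is bounded linearly by the different of the cover. If $K$ has characteristic $0$ and absolute ramification index $e$, the upper breaks of this extension are at most $e(n+\frac1{p-1})$, where $p^n$ is at most the degree of the cover and divides the order of its monodromy group. This bound is optimal, and it depends neither on the genus nor on the number of branch points. We deduce a bound for the conductor of the covering curve, and we extend Fontaine's ramification bound for torsion points of abelian varieties to all finite quotients of fundamental groups.
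\end{abstract}
\maketitle

Let $K$ be a complete discretely valued field whose residue field $k$ is algebraically closed of characteristic $p>0$. Let $v$ be the valuation with $v(K^\times)=\Z$, and put $e=v(p)$, so that $e=\infty$ in equal characteristic. For a finite Galois extension $M/K$, we denote by $b(M/K)$ its highest break, that is, the least $b\geq 0$ such that the upper ramification groups $\Gal(M/K)^u$ are trivial for all $u>b$.

Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $K$, and let $D\subset X(K)$ be a set of $r$ points, with $2g-2+r>0$. We assume that $(X,D)$ has \emph{stable reduction}: it extends to a stable marked curve $\cX$ over $\cO_K$. We speak of \emph{good reduction} if $\cX$ is smooth. By a \emph{cover} of $(X,D)$ we mean a finite morphism $f:Y\to X_{\Kb}$ over a separable closure $\Kb$, with $Y$ smooth and connected, which is \'etale outside $D$ and tamely ramified along $D$. The last condition is automatic in characteristic $0$. We put $E=f^{-1}(D)$.

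Over a large enough finite Galois extension $L/K$, the cover extends to a finite morphism $\varphi:\cY\to\cX'$ between semistable marked models of $(Y,E)$ and $(X,D)$; see \cite{Co,Li} and \cite[Thm.~A and \S5]{ABBR}. The map
\[\varphi^*\omega_{\cX'}(D)\longrightarrow\omega_{\cY}(E)\]
is an isomorphism on the generic fiber. It is locally the multiplication by a function $J$. We let $\delta(f)$ be the maximum of $v(J)$ at the generic points of the special fiber of $\cY$, and call it the \emph{different} of $f$. It is the maximum of the different function of \cite{CTT}, written additively; for the proofs below one may use any $\varphi$. The stable reduction theorem gives no control on $L$. Our main result provides such a control.

\begin{thm}\label{main}
Let $f$ be a cover of $(X,D)$ with different $\delta$, and put
\[c=\delta+\frac{\min(\delta,e)}{p-1}.\]
There exist a finite Galois extension $M/K$ with $b(M/K)\leq c$ and a model $Y_M\to X_M$ of $f$ over $M$, such that the points of $E$ are $M$-rational and $(Y_M,E)$ has stable reduction over $\cO_M$. If $(X,D)$ has good reduction, one can take $b(M/K)\leq\max(c-1,0)$.
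\end{thm}

Suppose that $K$ has characteristic $0$, and let $p^n$ be the largest size of an orbit of a $p$-subgroup of the monodromy group of $f$ on a general fiber. Then $\delta(f)\leq en$ (Lemma \ref{lem-diff}), so that
\[c\leq e\Bigl(n+\frac1{p-1}\Bigr).\]
Note that $p^n\leq\deg f$, and that $p^n$ divides the order of the monodromy group. For every $p$ and every $n\geq1$, this bound and its variant for good reduction are attained by Kummer covers of the line (Remark \ref{rem-sharp}).

The problem of controlling the wild monodromy of a cover has mostly been studied under restrictions on the group and on the base curve. If $p$ does not divide the order of the monodromy group, a tame extension suffices, by Grothendieck's theory of specialization; see \cite{SGA1,Be}. For Galois covers of $\bP^1$ branched at three points, Raynaud \cite{Ra} and Wewers \cite{We} treated the groups of order exactly divisible by $p$. There Wewers obtains a tame extension, which is better than what our general bound gives. For three-point covers with a cyclic Sylow subgroup of order $p^n$, Obus bounded the exponent of the wild monodromy group \cite{Ob2}, and he showed that the breaks over $\Q_p^{\mathrm{ur}}$ are less than $n$ when the group is moreover $p$-solvable \cite{Ob1}. Explicit results are available for certain cyclic covers of the line \cite{CM,LM}. Recent work on conductors of covers assumes that $p$ exceeds the degree \cite{Sp}, that the cover is cyclic and tame \cite{OSS}, or that it is \'etale over a proper model \cite{KP}. For an arbitrary cover one can apply the bounds of Brumer and Kramer \cite{BK} to the Jacobian of $Y$, but these allow breaks of the order of $e\log_p g(Y)$. To our knowledge, no bound independent of the genus was available for a general monodromy group. Theorem \ref{main} has no hypothesis on the group or on the genus, it allows bad reduction of the base, and it holds in equal characteristic too.

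The proof goes by deformation. An element $\sigma$ of a high ramification group of $L/K$ moves a uniformizer of $L$ inside a disc on which its minimal polynomial is very small. This way of viewing the upper numbering is due to Deligne \cite{De}, Fontaine \cite{Fo}, and Abbes and Saito \cite{AS}. It provides an approximate family of covers over the disc, joining $\varphi$ to its conjugate. We correct this into a true family, using the fact that $\varphi$ is dominated by its linear term at the relevant scale (Lemma \ref{lem-key}). The estimate that gives $e/(p-1)$ there is classical, cf.\ \cite{DR}. The estimate that gives $\delta/(p-1)$, by discarding the terms of degree $2,\dots,p-1$, is the one used by Tian for finite flat group schemes \cite[\S1]{Ti}. Finally, tame covers are rigid, so the family is constant. It follows that $\sigma$ lifts to $Y$ in such a way that it acts trivially on the stable reduction.

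In section 2 we give two applications in characteristic $0$. If a cover $Y\to X$ of degree $d$ is defined over $K$, we show that the curve $Y$ itself becomes semistable over an extension with highest break at most $e(\lfloor\log_pd\rfloor+\frac1{p-1})$. For fixed $K$ and $d$, its conductor is therefore at most linear in its genus (Theorem \ref{thm-cond}). We then bound the ramification of the Galois action on $\Hom(\pi_1,\Gamma)$, for any finite group $\Gamma$ and any projective variety with a strictly semistable projective model (Theorem \ref{thm-pi}). For an abelian variety with good reduction and $\Gamma=\Z/p^n\Z$, this is Fontaine's bound \cite{Fo}.

\subsection{Notation}
We fix a uniformizer $\pi$ of $K$, we put $G_K=\Gal(\Kb/K)$, and we extend $v$ to $\Kb$. Ramification groups are numbered as in \cite{Se}; the indices of \cite{Fo} and \cite{AS} are larger by $1$. A semistable marked curve is a flat family of nodal curves with disjoint sections in the smooth locus. Log structures are fine and saturated, in the sense of \cite{KK}. A closed subscheme always carries the induced log structure.

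\section{Proof of Theorem \ref{main}}

We begin with the facts on log curves that will be used.

\subsection{}\label{recall}
Let $B$ be a noetherian complete adic ring, let $V=\Spf B$ be endowed with a log structure, and let $I\subset B$ be an ideal of topologically nilpotent elements. The next two statements follow from \cite[3.9 and 3.14]{KK} by successive approximation.

(a) A morphism from $V$ modulo $I$ to a log smooth (formal) scheme lifts to $V$. An affine formal scheme which is log smooth over $V$ modulo $I$ has a log smooth lifting over $V$, and any two such liftings are isomorphic as liftings.

(b) Let $W$ be log smooth of relative dimension $1$ over some base, and let $x$ be a section of its log structure such that $d\log x$ is a basis of the log differentials. Such an $x$ exists \'etale locally. Given $\psi:V\to W$, the morphisms $\psi'$ congruent to $\psi$ modulo $I$ correspond bijectively to the elements $z\in I$, by the rule $\psi'^*x=(1+z)\,\psi^*x$.

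Here all morphisms are taken over the base in question. We endow $\Mb_{g,r}$ with the log structure of its boundary. The forgetful morphism $\Mb_{g,r+1}\to\Mb_{g,r}$ is then the universal stable log curve; in particular it is log smooth \cite{Kn,KF}. The scheme of isomorphisms between two stable marked curves is finite and unramified over the base \cite{Kn}.

\subsection{}\label{setup}
Fix $L$ and $\varphi:\cY\to\cX'$ as in the introduction. Let $\varpi$ be a uniformizer of $L$. After enlarging $L$, we can find powers $\Delta$ and $\eta$ of $\varpi$ with
\[v(\Delta)=\delta,\qquad v(\eta)=\frac{\min(\delta,e)}{p-1}.\]
Let $S_L$ be $\Spec\cO_L$ with the log structure of the closed point. We give $\cX'$ and $\cY$ the log structures of their special fibers and marked sections. They are log curves over $S_L$, and $\varphi$ is a morphism of log schemes. As $\cY$ is normal, the function $J$ divides $\Delta$.

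Let $S_K$ be $\Spec\cO_K$, with the trivial log structure if $(X,D)$ has good reduction, and with the log structure of the closed point otherwise. In both cases $\cX$ defines a morphism of log stacks $S_K\to\Mb_{g,r}$. Let $H\subset\Gal(L/K)$ be the union of the groups $\Gal(L/K)^u$, for $u>\max(c-1,0)$ in the case of good reduction, and for $u>c$ otherwise. We shall see that $M=L^H$ has the required properties.

Fix $\sigma\in H$ with $\sigma\neq1$. Let $R=\cO_L\langle s\rangle$ be the $\varpi$-adic completion of $\cO_L[s]$, and put
\[t=\varpi+s(\sigma\varpi-\varpi)\in R.\]
Since $\sigma$ lies in the wild inertia group, we have $t\in\varpi R^\times$. Let $S$ be $\Spf R$ with the log structure generated by $t$. It has a natural morphism to $S_K$. Let $P\in\cO_K[T]$ be the minimal polynomial of $\varpi$, and put
\[Q=\begin{cases}P(t)&\text{in the case of good reduction,}\\ P(t)/\pi&\text{otherwise.}\end{cases}\]
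Note that $Q$ vanishes at $s=0$ and at $s=1$.

\begin{lemma}\label{lem-disc}
\emph{(i)} We have $Q=\Delta\eta q$ with $q\in\varpi R$.

\emph{(ii)} Let $S_Q\subset S$ be defined by $Q$. The rule $\varpi\mapsto t$ defines a strict morphism $\rho:S_Q\to S_L$ over $S_K$.
\end{lemma}

\begin{proof}
We have $P(t)=\prod_\tau(t-\tau\varpi)$, where $\tau$ runs over $\Gal(L/K)$. The Gauss valuation of $P(t)$ is thus
\[\sum_\tau\min\bigl(v(\varpi-\tau\varpi),\,v(\varpi-\sigma\varpi)\bigr).\]
By \cite[IV, \S3, Lemma 3], this sum equals $u+1$, where $u$ is the largest number such that $\sigma\in\Gal(L/K)^u$. By the definition of $H$, the Gauss valuation of $Q$ is greater than $c=v(\Delta\eta)$. This gives (i).

As $\cO_L=\cO_K[T]/(P)$ and $Q$ divides $P(t)$, the rule $\varpi\mapsto t$ defines a homomorphism of $\cO_K$-algebras $\cO_L\to R/(Q)$, and a strict morphism $\rho$. This proves (ii) in the case of good reduction. In the other case we must also compare the two images of $\pi$ in the log structure of $S_Q$. Write $P(T)=T^N-\pi A(T)$, where $A\in\cO_K[T]$ and $A(0)$ is a unit. Then
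\[\pi=\varpi^NA(\varpi)^{-1}\ \text{ in }\cO_L,\qquad \pi=t^N(A(t)+Q)^{-1}\ \text{ in }R.\]
The units $A(t)$ and $A(t)+Q$ agree on $S_Q$, as required.
\end{proof}

The morphism $\rho^*\varphi$ is a family over $S_Q$ whose fibers at $s=0$ and $s=1$ are $\varphi$ and $\sigma^*\varphi$. Modulo $\varpi$, it is the constant family $\varphi_k\times\Spec k[s]$. We extend its target to $S$ first, and then the family itself.

\begin{prop}\label{prop-target}
There exist a projective log curve $\tX$ over $S$ and a morphism of marked curves $\tX\to\cX\otimes_{\cO_K}R$ with the following properties. Its reduction modulo $Q$ is the pull-back by $\rho$ of the log curve $\cX'$ and of the contraction $\cX'\to\cX\otimes\cO_L$, and it is an isomorphism over $R[1/\varpi]$.
\end{prop}

\begin{proof}
Choose $m$ further disjoint sections in the smooth locus of $\cX'$ so as to make it a stable marked curve. We get an $S_K$-morphism from $S_L$ to
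\[\cN=\Mb_{g,r+m}\times_{\Mb_{g,r}}S_K,\]
which is a projective log smooth scheme over $S_K$. By \ref{lem-disc}(ii) and \ref{recall}(a), its composite with $\rho$ lifts to an $S_K$-morphism $S\to\cN$. Let $\tX$ be the pull-back of the universal log curve, with the $m$ auxiliary markings omitted. Its stabilization is $\cX\otimes R$, by the definition of $\cN$. The smoothing parameters of its nodes are sections of the log structure of $S$, so they divide a power of $\varpi$. Hence $\tX$ is smooth over $R[1/\varpi]$, and there it coincides with its stabilization.
\end{proof}

\begin{prop}\label{prop-cover}
There exist a projective log curve $\tY$ over $S$ and a finite morphism $\widetilde\varphi:\tY\to\tX$ which coincides with $\rho^*\varphi$ modulo $\eta q$ and is log \'etale over $R[1/\varpi]$.
\end{prop}

The proof rests on the following lemma, which we establish at the end of the section. The \emph{Jacobian} of a morphism of log curves is the function, locally defined up to a unit, by which it acts on log differentials.

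\begin{lemma}\label{lem-key}
Let $V$ be a formal log curve over $S$, not necessarily proper, and let $\psi:V\to\tX$ be an $S$-morphism whose Jacobian divides $\Delta$. For every $S$-morphism $\psi':V\to\tX$ congruent to $\psi$ modulo $Q$, there is a unique $S$-automorphism $\alpha$ of $V$ such that $\alpha\equiv\mathrm{id}$ modulo $\eta q$ and $\psi'=\psi\circ\alpha$.
\end{lemma}

\begin{proof}[Proof of \ref{prop-cover}]
Cover $\cY$ by affine open subsets $U_i$. By \ref{recall}(a), the formal scheme $\rho^*U_i$ lifts to a formal log curve $V_i$ over $S$, and the restriction of $\rho^*\varphi$ lifts to a morphism $\psi_i:V_i\to\tX$.

We check that the Jacobian $J_i$ of $\psi_i$ divides $\Delta$. Write $\Delta=\varpi^a$. Modulo $Q$, the function $J_i$ is $\rho^*J$, which divides $t^a$. So $J_i$ locally divides an element of the form $t^a+Qh$. This element is the product of $\Delta$ and a unit, because $t\in\varpi R^\times$ and $Q\in\Delta\varpi R$.

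By \ref{recall}(a) again, over $U_i\cap U_j$ there is an isomorphism $\gamma_{ij}$ from $V_j$ to $V_i$ which is the identity modulo $Q$. The morphisms $\psi_i\circ\gamma_{ij}$ and $\psi_j$ are congruent modulo $Q$. By Lemma \ref{lem-key}, we can modify $\gamma_{ij}$ so that
\[\gamma_{ij}\equiv\mathrm{id}\pmod{\eta q}\qquad\text{and}\qquad\psi_i\circ\gamma_{ij}=\psi_j.\]
These two conditions determine $\gamma_{ij}$ on every open subset, by the uniqueness in the lemma. Hence the $\gamma_{ij}$ satisfy the cocycle condition. The $V_i$ and the $\psi_i$ thus glue to a morphism $\widetilde\varphi:\tY\to\tX$ of formal log curves which equals $\rho^*\varphi$ modulo $\eta q$.

This morphism is finite modulo $\varpi$. It is therefore finite, and it is algebraic by Grothendieck's existence theorem. Its Jacobian divides $\Delta$, so it is log \'etale over $R[1/\varpi]$.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
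Let $\cY^{\st}$ and $\tY^{\st}$ be the stabilizations of the marked curves $\cY$ and $\tY$. As in \ref{prop-target}, the curve $\tY$ is smooth over $R[1/\varpi]$. So stabilization changes nothing there, and $\widetilde\varphi$ is there a family of tame covers of the fixed marked curve $(X,D)$. Its fiber at $s=0$ is $f$.

Consider the finite unramified $R$-scheme
\[T=\Isom_R(\cY^{\st}\otimes_{\cO_L}R,\ \tY^{\st}).\]
Modulo $\varpi$, both curves are equal to $\cY^{\st}_k\otimes k[s]$. The identity is a section of $T$ over $k[s]$, whose image is open and closed. Since $R$ is $\varpi$-adically complete, this image lifts to an open and closed subscheme $T_0$ of $T$. By Nakayama's lemma, $T_0=\Spec(R/\mathfrak a)$ for some ideal $\mathfrak a$. At $s=0$ the two curves are equal, and the corresponding $\cO_L$-point of $T$ lies in $T_0$.

A log \'etale morphism lifts uniquely along nilpotent thickenings \cite[3.14]{KK}. Together with the existence theorem, this shows that over $L[[s]]$ the cover $\widetilde\varphi$ is isomorphic to the constant cover $f$, by an isomorphism which is the identity at $s=0$. This is an $L[[s]]$-point of $T$, and it lies in $T_0$ because its closed point does. The homomorphism $R\to L[[s]]$ is injective, so $\mathfrak a=0$. We have thus obtained an isomorphism
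\[\cY^{\st}\otimes_{\cO_L}R\xrightarrow{\ \sim\ }\tY^{\st}\]
which is the identity modulo $\varpi$. Over $R[1/\varpi]$ it commutes with the maps to $X$, since it does so over $L[[s]]$. Setting $s=1$, we get an isomorphism of marked curves
\begin{equation}\label{eq-theta}
\theta_\sigma:\cY^{\st}\xrightarrow{\ \sim\ }\sigma^*\cY^{\st}
\end{equation}
which is the identity on the special fiber and commutes with the maps to $X_L$ on the generic fiber. There is at most one isomorphism with the first property, because the scheme of isomorphisms is unramified.

Now let $\sigma$ vary in $H$, and put $M=L^H$. Let $\Lambda$ be the universal deformation ring over $\cO_K$ of the stable marked curve $\cY^{\st}_k$, and let $\lambda:\Lambda\to\cO_L$ be the homomorphism that classifies $\cY^{\st}$. The existence of \eqref{eq-theta} says that $\sigma\circ\lambda=\lambda$ for all $\sigma\in H$. Hence $\lambda$ takes values in $\cO_M$, and $\cY^{\st}$ descends to a stable marked curve over $\cO_M$. The corresponding descent datum is trivial on the special fiber, so it is given by the $\theta_\sigma$. It is therefore compatible with $f$, and $f$ descends to $M$ as well. Finally, $H$ is normal in $\Gal(L/K)$, and the upper numbering is compatible with quotients. The definition of $H$ thus gives the stated bounds on $b(M/K)$. \qed

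\begin{proof}[Proof of \ref{lem-key}]
In view of the uniqueness assertion, the question is \'etale local. We may assume that $V=\Spf B$, that the log differentials of the target have a basis $d\log x$, and that those of $V$ have a basis $d\log y$. Write $\psi^*d\log x=J\,d\log y$, so that $J$ divides $\Delta$.

By \ref{recall}(b), there is a unique $S$-morphism $\tau:\Spf B[[z]]\to V$ which is the identity modulo $z$ and satisfies $\tau^*y=(1+z)y$. Define a power series $F(z)=\sum_{i\geq1}a_iz^i\in B[[z]]$ by
\[\tau^*\psi^*x=(1+F(z))\,\psi^*x.\]
Taking logarithmic derivatives with respect to $z$, we find
\begin{equation}\label{eq-der}
\frac{F'(z)}{1+F(z)}=\frac{\tau^*J}{1+z}.
\end{equation}

We claim that $\tau^*J\in J\cdot B[[z]]$. The ring $B$ is normal and $B/\varpi B$ is reduced, because $V$ is a nodal curve over the regular ring $R$ which is smooth over $R[1/\varpi]$. The coefficients of $\tau^*J/J$ lie in $B[1/\varpi]$, where $J$ is a unit. Let $\mathfrak p$ be a minimal prime over $\varpi B$. In the discrete valuation ring $B_{\mathfrak p}$ we have $J=\varpi^jJ_0$, with $J_0$ a unit. The homomorphism $\tau^*$ is $R$-linear and extends to $B_{\mathfrak p}\to B_{\mathfrak p}[[z]]$. So $\tau^*J/J=\tau^*J_0/J_0$ has coefficients in $B_{\mathfrak p}$. The claim follows by normality. From \eqref{eq-der} we now get
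\begin{equation}\label{eq-coef}
a_1=J\qquad\text{and}\qquad ia_i\in JB\quad\text{for all }i\geq1.
\end{equation}

Next we show that
\begin{equation}\label{eq-est}
a_i\eta^{i-1}\in JB\quad\text{for all }i\geq2.
\end{equation}
If $\delta\geq e$, then $v(\eta^{i-1})=\frac{(i-1)e}{p-1}\geq v(i)$, and \eqref{eq-est} follows from \eqref{eq-coef}. Suppose that $\delta<e$. For $i<p$ the integer $i$ is a unit, so $a_i\in JB$ by \eqref{eq-coef}. For $i\geq p$ we have $v(\eta^{i-1})=\frac{(i-1)\delta}{p-1}\geq\delta$, so $\eta^{i-1}\in JB$. This proves \eqref{eq-est}.

We can therefore write
\[F(\eta w)=J\eta\,\Phi(w),\qquad\text{with }\Phi(w)\in w+w^2B[[w]].\]
The series $\Phi$ has a compositional inverse in $wB[[w]]$, and $q$ is topologically nilpotent. Hence $\Phi$ induces a bijection of $qB$ onto itself. Since $J\eta$ is not a zero divisor, $F$ induces a bijection
\begin{equation}\label{eq-bij}
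F:\eta qB\xrightarrow{\ \sim\ }J\eta qB.
\end{equation}

By \ref{recall}(b), the endomorphisms of $V$ congruent to the identity modulo $\eta q$ are the specializations $\alpha_z$ of $\tau$ at the elements $z\in\eta qB$. They are automorphisms, as they are the identity modulo $\varpi$. Write $\psi'^*x=(1+h)\psi^*x$ with $h\in QB$. By \ref{recall}(b) once more, we have $\psi\circ\alpha_z=\psi'$ if and only if $F(z)=h$. But $QB=\Delta\eta qB\subset J\eta qB$. So \eqref{eq-bij} shows that this equation has exactly one solution $z\in\eta qB$.
\end{proof}

\section{Applications to conductors and fundamental groups}

From now on $K$ has characteristic $0$. We put
\[c_0=0\qquad\text{and}\qquad c_n=e\Bigl(n+\frac1{p-1}\Bigr)\quad\text{for }n\geq1.\]

\subsection{}
Let $\Gamma$ be a group of permutations of a set with $d$ elements. We define $n_p(\Gamma)$ by the condition that $p^{n_p(\Gamma)}$ is the largest size of an orbit of a $p$-subgroup of $\Gamma$. Thus $p^{n_p(\Gamma)}$ is at most $d$ and divides the order of $\Gamma$. The number $n_p$ does not increase when we pass to a subgroup, or restrict the action to an orbit. The monodromy group of a cover is always viewed as acting on an unramified fiber.

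The next two lemmas are known, cf.\ \cite{CTT} and \cite{BK}. We include the short proofs.

\begin{lemma}\label{lem-diff}
If $f$ is a cover of $(X,D)$ with monodromy group $\Gamma$, then $\delta(f)\leq e\,n_p(\Gamma)$.
\end{lemma}

\begin{proof}
We may enlarge $L$ so that the Galois closure of $L(Y)/L(X)$ has group $\Gamma$. Consider a component of $\cY_k$, and let $p^j$ be its inseparable degree over its image in $\cX'_k$. Both special fibers are reduced, so $p^j$ is the degree of the extension of the strictly henselian local rings at the two generic points. It is therefore the size of an orbit of an inertia subgroup of $\Gamma$. A Sylow $p$-subgroup of this inertia group is still transitive on the orbit, whence $j\leq n_p(\Gamma)$.

At a general closed point of the component, $\varphi$ is given in formal coordinates by $x=\sum_{i\geq1}a_iy^i\in\cO_L[[y]]$, where $a_{p^j}$ is a unit. The derivative $J=dx/dy$ is the product of a constant and a unit. This constant divides the coefficient $p^ja_{p^j}$, so $v(J)\leq ej$.
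\end{proof}

\begin{lemma}\label{lem-field}
Suppose that $G_K$ acts on a finite set through a faithful action of $\Gamma=\Gal(M/K)$. Then $b(M/K)\leq c_n$, where $n=n_p(\Gamma)$.
\end{lemma}

\begin{proof}
Let $P=\sum_{i=0}^N u_iT^i$ be an Eisenstein polynomial of degree $N>1$, and let $\vartheta$ be a root. The highest break of the splitting field of $P$ is
\begin{equation}\label{eq-break}
v(P'(\vartheta))+\max_{\vartheta'\neq\vartheta}v(\vartheta'-\vartheta)-1,
\end{equation}
where $\vartheta'$ runs over the other roots; see \cite[Appendice]{De} or \cite[\S6]{AS}.

A tame base change multiplies $b(M/K)$ and $e$ by the same factor. So we may assume that $\Gamma$ is a $p$-group, and it suffices to bound \eqref{eq-break} when $N=p^j$ with $1\leq j\leq n$. Write $P(\vartheta(1+z))/\pi=\sum_{l\geq1}a_lz^l$. Then
\[la_l=\sum_{i=l}^N\binom{i-1}{l-1}\,\frac{iu_i\vartheta^i}{\pi}.\]
The nonzero elements $iu_i\vartheta^i/\pi$, for $1\leq i\leq N$, have distinct valuations. Hence $v(la_l)\geq v(a_1)$ for all $l$, and $v(a_1)\leq v(N)=ej$. By the Newton polygon, every nonzero root $z$ satisfies $v(z)\leq\frac e{p-1}$. The number \eqref{eq-break} equals $v(a_1)+\max v(z)$, so it is at most $c_j$.
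\end{proof}

\begin{thm}\label{thm-cond}
Let $(X,D)$ be a marked curve with stable reduction over $K$.

\emph{(i)} Let $f$ be a cover of $(X,D)$ with monodromy group $\Gamma$, and put $n=n_p(\Gamma)$. The conclusion of Theorem \ref{main} holds with $c_n$ in place of $c$.

\emph{(ii)} Let $Y$ be a smooth projective geometrically connected curve over $K$, and let $f:Y\to X$ be a finite $K$-morphism which is \'etale outside $D$. Let $\Gamma$ be the group of the Galois closure of $K(Y)/K(X)$, and put $n=n_p(\Gamma)\leq\log_p\deg f$. Then $Y$ has semistable reduction over a Galois extension $M/K$ with $b(M/K)\leq c_n$. For every prime $\ell\neq p$, the Swan conductor of $Y$ satisfies
\[\Sw H^1(Y_{\Kb},\Q_\ell)\leq2\,(g(Y)-g(X))\,c_n.\]
\end{thm}

\begin{proof}
Statement (i) follows from Theorem \ref{main} and Lemma \ref{lem-diff}.

For (ii), choose $x\in X(K)$ outside $D$. This is possible because the smooth points of $\cX_k$ lift. The marked curve $(X,D\cup\{x\})$ again has stable reduction. By (i), there are a Galois extension $M_1/K$ with $b(M_1/K)\leq c_n$ and a model $Y_1$ of the cover $Y_{\Kb}$ over $M_1$, such that $Y_1$ has semistable reduction and its points above $x$ are rational. Let $M_2$ be the splitting field of $f^{-1}(x)$. Its Galois group acts on this fiber as a subgroup of $\Gamma$, so $b(M_2/K)\leq c_n$ by Lemma \ref{lem-field}. The same bound then holds for $M=M_1M_2$.

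An isomorphism between two connected covers is determined by its effect on one unramified fiber. The points of $Y$ and $Y_1$ above $x$ are all $M$-rational. Hence the isomorphism $Y_{\Kb}\simeq Y_{1,\Kb}$ is invariant under $G_M$, and $Y_M$ has semistable reduction.

For $u>c_n$, the group $G_K^u$ is a pro-$p$ subgroup of $G_M$. It acts on $H^1(Y_{\Kb},\Q_\ell)$ unipotently and through a finite quotient, hence trivially. So all the slopes of this representation are at most $c_n$. The direct summand $H^1(X_{\Kb},\Q_\ell)$ is tame, which gives the last inequality.
\end{proof}

\begin{rem}\label{rem-sharp}
Let $n\geq1$, and assume that $K$ contains the $p^n$-th roots of unity. Recall that $(\bP^1,D)$ has stable reduction for every $D\subset\bP^1(K)$ with at least three points.

(i) Consider the cover $y^{p^n}=x$, with $D=\{0,1,\infty,a\}$. If all points above $D$ are rational on some model over $M$, then $M$ contains $a^{1/p^n}$. For $a=\pi$, formula \eqref{eq-break} gives $b(M/K)\geq c_n$. Now take $a=a_0^{p^n}(1+\pi)$, where $a_0$ is a unit whose residue is not $1$. Then $(\bP^1,D)$ has good reduction, and \eqref{eq-break} applied to $(1+T)^{p^n}-1-\pi$ gives $b(M/K)\geq c_n-1$. So both bounds in \ref{thm-cond}(i) are optimal.

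(ii) The bound on $b(M/K)$ in \ref{thm-cond}(ii) is optimal as well, although no marked points appear in its conclusion. Let $h\in K[x]$ have simple roots, all in $K$, and large degree. Consider the smooth projective curves $y^{p^n}=h(x)$ and $y^{p^n}=\pi h(x)$. If both have stable reduction over $\cO_M$, then every geometric isomorphism between them is defined over $M$, since the scheme of isomorphisms is finite and unramified over $\cO_M$. Hence $\pi^{1/p^n}\in M$. At least one of the two curves therefore requires an extension with highest break $c_n$.
\end{rem}

\subsection{}\label{pointed}
We turn to fundamental groups. We consider pointed varieties $(U,x)$ over $K$ of one of the following two kinds.
\begin{itemize}
\item $U=X\setminus D$ is a curve, $x\in U(K)$, and $(X,D\cup\{x\})$ has stable reduction.
\item $U$ is smooth, projective and geometrically connected, $x\in U(K)$, and $U$ has a regular projective model whose special fiber is a reduced divisor with simple normal crossings.
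\end{itemize}
In both cases we say that $(U,x)$ is \emph{semistable}, and that it has \emph{good reduction} if the model is smooth. The group $G_K$ acts on $\pi_1(U_{\Kb},x)$.

\begin{thm}\label{thm-pi}
Let $(U,x)$ be semistable, let $\Gamma$ be a finite permutation group, and put $n=n_p(\Gamma)$. Then $G_K^u$ acts trivially on the set $\Hom(\pi_1(U_{\Kb},x),\Gamma)$ of continuous homomorphisms for all $u>c_n$. In the case of good reduction, this holds for all $u>\max(c_n-1,0)$.
\end{thm}

\begin{proof}
Suppose first that $U$ is of the first kind. A homomorphism to $\Gamma$ is given by a finite \'etale cover of $U_{\Kb}$ together with a numbering of its fiber above $x$. Apply \ref{thm-cond}(i) to each connected component, viewed as a cover of $(X,D\cup\{x\})$. The cover and its numbering are then defined over an extension $M$ with $G_K^u\subset G_M$. So the homomorphism is fixed by $G_K^u$.

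Let now $U$ be of the second kind, of dimension at least $2$, and embed its model in a projective space. The point $x$ extends to a section through the smooth locus. The quadrics containing this section reduce to all the quadrics through $x_k$. By Bertini's theorem, a general one is transversal to all the strata of the special fiber. It cuts out a pointed variety $(U',x)$ which is again semistable, and which has good reduction if $(U,x)$ has. By the Lefschetz theorem, the $G_K$-equivariant map $\pi_1(U'_{\Kb},x)\to\pi_1(U_{\Kb},x)$ is surjective. By induction we are reduced to a projective curve. If its genus is $0$ there is nothing to prove. Otherwise it is of the first kind, with $D=\emptyset$.
\end{proof}

Theorem \ref{thm-pi} remains true for a perfect residue field, as one sees by passing to the completion of the maximal unramified extension. It thus has the following global form, where $\rd$ denotes the root discriminant.

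\begin{cor}
Let $F$ be a number field, and let $(U,x)$ be a pointed variety over $F$ which is semistable at all finite places and has good reduction outside a finite set $\Sigma$ of them. Let $\Gamma$ be a finite permutation group, and let $F_\Gamma$ be the smallest extension of $F$ whose absolute Galois group acts trivially on $\Hom(\pi_1(U_{\overline F},x),\Gamma)$. Then
\[\rd(F_\Gamma)\leq\rd(F)\cdot\prod_{\mathfrak p\in\Sigma}N(\mathfrak p)^{1/[F:\Q]}\cdot\prod_{p\,\mid\,\#\Gamma}p^{\,n_p(\Gamma)+\frac1{p-1}}.\]
\end{cor}

\begin{proof}
The different of a finite Galois extension $M/K$ has valuation less than $b(M/K)+1$ \cite[\S1]{Fo}. Let $\mathfrak p$ be a place of $F$ above $p$, and put $n=n_p(\Gamma)$. By Theorem \ref{thm-pi}, the different of $F_\Gamma/F$ has $\mathfrak p$-adic valuation at most $c_n+1$ if $\mathfrak p\in\Sigma$, and at most $c_n$ if $\mathfrak p\notin\Sigma$ and $n\geq1$. If $\mathfrak p\notin\Sigma$ and $n=0$, then $p$ does not divide $\#\Gamma$, and $\mathfrak p$ is unramified in $F_\Gamma$ by Grothendieck's specialization theorem \cite[XIII]{SGA1}. Taking the product over all $\mathfrak p$ gives the inequality.
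\end{proof}

\end{document}
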